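\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\sm}{\mathfrak s}
\newcommand{\fe}{\mathfrak e}
\newcommand{\tA}{\tilde A}
\newcommand{\la}{\langle}
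\newcommand{\ra}{\rangle}

\title{Low Mach number limit for the free surface Navier--Stokes system with ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional compressible Navier--Stokes system with a free surface has strong solutions on a time interval independent of the Mach number $\ep$, for ill-prepared initial data. This removes the hypothesis of Masmoudi, Rousset and Sun that the acoustic part of the data is $O(\sqrt\ep)$. Every limit solves the incompressible system with an additional normal stress on the surface, the radiation pressure of the acoustic modes trapped in the fluid layer. This stress vanishes if the acoustic part of the data tends to zero, at any rate. It does not vanish in general, so the expected convergence theorem is false for ill-prepared data.
\end{abstract}

\maketitle

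\section{Introduction}

A weakly compressible viscous fluid fills the layer $\Omega_t=\{(y,z):y\in\R^2,\ -1<z<h(t,y)\}$. Its density and velocity obey
\begin{equation}\label{CNS}
\p_t\rho+\dv(\rho u)=0,\qquad \rho(\p_tu+u\cdot\na u)-\dv\cL u+\frac{\na\sigma}{\ep}=0,\qquad \sigma=\frac{P(\rho)-P(1)}{\ep}.
\end{equation}
Here $\cL u=2\mu Su+\lambda(\dv u)I$, $Su$ is the symmetric part of $\na u$, $\mu>0$ and $2\mu+3\lambda>0$. The pressure law $P$ is smooth and $P'>0$. We have normalized the reference density to $1$, and we also take $P'(1)=1$. Let $\Sigma_t=\{z=h(t,y)\}$, $N=(-\na h,1)$ and $a\in\R$. The boundary conditions are
\begin{equation}\label{BC}
\p_th=u\cdot N,\quad \cL u\,N=\frac\sigma\ep N\ \text{ on }\Sigma_t,\qquad u_3=0,\quad \mu\p_3u_j=au_j\ (j=1,2)\ \text{ on }\{z=-1\}.
\end{equation}
As $\ep\to0$, one expects to find the case $r=0$ of the system
\begin{equation}\label{INS}
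\p_tu+u\cdot\na u-\mu\Delta u+\na p=0,\quad \dv u=0\ \text{ in }\Omega_t,\qquad (2\mu Su-pI)N=rN\ \text{ on }\Sigma_t,
\end{equation}
with the same kinematic and bottom conditions.

Data are called well-prepared if $(\na\sigma_0,\dv u_0)=O(\ep)$, and ill-prepared if these quantities are only bounded. In the whole space the two cases go back to Klainerman and Majda \cite{KM} and to Ukai \cite{Uk}. In fixed domains, ill-prepared data are treated in \cite{LM} for weak solutions and in \cite{MRS0,Sun} for strong solutions with slip conditions. See \cite{MSWZ,GJJO} for recent work on no-slip conditions. For free boundaries, the inviscid results \cite{LL,DL,LZ} require prepared data, and the viscous result \cite{Ou} is one-dimensional.

The closest work is that of Masmoudi, Rousset and Sun \cite{MRS}, on the system \eqref{CNS}--\eqref{BC} itself. They prove uniform bounds in conormal spaces of order $m\ge7$, and convergence to \eqref{INS} with $r=0$, for \emph{slightly well-prepared} data: $(\na\sigma_0,\dv u_0)=O(\ep^{1/2})$. They need this hypothesis to control the surface. To our knowledge it has not been weakened since. Here we remove it, and we determine what happens to the limit when it is removed.

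\subsection{Reformulation in a fixed domain}
We consider data with $h_0\in H^{5/2}(\R^2)$ and $(\sigma_0,u_0)\in H^2(\Omega_0)$ which satisfy the stress and bottom conditions in \eqref{BC}, and such that
\begin{equation}\label{H}
1+h_0\ge\frac1M,\qquad |h_0|_{H^{5/2}}+\|(\sigma_0,u_0)\|_{H^1(\Omega_0)}+\ep\|(\sigma_0,u_0)\|_{H^2(\Omega_0)}\le M .
\end{equation}
We call such data \emph{$M$-bounded}. They may depend on $\ep$.

Let $\cS=\R^2\times(-1,0)$, with top $\Sigma$ and bottom $\Gamma$, and let $\Lambda=(1-\Delta_y)^{1/2}$. For $\delta_0=\delta_0(M)$ small, the map
\[
\eta_0(y,z)=\big(y,\ z+(1+z)e^{\delta_0z\Lambda}h_0(y)\big)
\]
is a diffeomorphism from $\cS$ onto $\Omega_0$. Its Jacobian is at least $1/(2M)$, and $\|\eta_0-\mathrm{id}\|_{H^3}\le C(M)$. We use the Lagrangian map $\eta$, given by $\p_t\eta=v:=u\circ\eta$ and $\eta(0)=\eta_0$. We keep the letters $\rho,\sigma$ for $\rho\circ\eta,\sigma\circ\eta$, and we set
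\[
F=\na\eta,\qquad J=\det F,\qquad \cof F=JF^{-T},\qquad D=\p_tJ=\cof F:\na v,\qquad \dot v=\ep\p_tv .
\]
The pull-backs by $\eta$ of the usual operators are written $\na^\eta,\dv^\eta,S^\eta,\cL^\eta$. We write $\na^0,\dv^0,\cL^0$ when $\eta=\eta_0$.

Let $V=\{\phi\in H^1(\cS)^3:\phi_3|_\Gamma=0\}$. The system becomes $\rho J=\varrho:=\rho_0J_0$ together with
\begin{equation}\label{Lag}
\int\varrho\,\p_tv\cdot\phi+B_\eta(v,\phi)=\frac1\ep\int\sigma\cof F:\na\phi\qquad(\phi\in V),
\end{equation}
where $v(t)\in V$ and
\[
B_\eta(v,\phi)=\int J\cL^\eta v:\na^\eta\phi+a\int_\Gamma(\cof F)_{33}\,v\cdot\phi .
\]
Integrals are over $\cS$ unless otherwise indicated.

\subsection{Function spaces and notations}
The symbol $\bp$ stands for $\p_1$ or $\p_2$. We use spaces with one extra horizontal derivative,
\[
\|f\|_{X^s}=\|\Lambda f\|_{H^s(\cS)},\qquad H^{s+1}\subset X^s\subset H^s\qquad(0\le s\le1).
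\]
For a Banach space $Z$ we write $L^pZ=L^p(0,T;Z)$. We extend $f:[0,T]\to Z$ by the constant $f(0)$ for $t<0$, and define $\delta_\tau f(t)=f(t)-f(t-\tau)$ and
\[
[f]_{\beta,Z}=\sup_{\tau>0}\tau^{-\beta}\|\delta_\tau f\|_{L^2Z},\qquad \|f\|_{\cY(Z)}=\sup_{[0,T]}\|f\|_Z+[f]_{1/2,Z}.
\]
A \emph{strong solution} is a solution of \eqref{Lag} such that
\begin{equation}\label{class}
v\in C([0,T];H^2\cap V),\qquad \na v\in L^2X^1,\qquad \p_tv\in C([0,T];L^2)\cap L^2V.
\end{equation}
The quantity that we bound uniformly is
\begin{align*}
\cN_T={}&\|\dot v\|_{L^\infty L^2\cap L^2H^1}+\|D\|_{L^\infty L^2\cap L^2X^0}+\|(\sigma,\ep\na v)\|_{L^\infty H^1\cap L^2X^1}+\|\ep\sigma\|_{\cY(X^1)}\\
&+\|v\|_{L^\infty X^0\cap L^2X^1}+\|F-F_0\|_{\cY(X^1)} .
\end{align*}

Let $\cV=\{\chi\in V:\dv\chi=0\}$, and let $r\in L^\infty(0,T;L^1\cap L^2(\Sigma))$. A \emph{weak solution} of \eqref{INS} is a pair with $\eta=\eta_0+\int_0^tv$, $v\in C([0,T];L^2)\cap L^\infty X^0\cap L^2(X^1\cap V)$, $F-F_0\in\cY(X^1)$ and $J=J_0$, such that
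\begin{equation}\label{weak}
\frac d{dt}\int F^Tv\cdot\chi+B_\eta(v,J^{-1}F\chi)=\int_\Sigma\Big(\frac{|v|^2}2+r\Big)\chi_3\qquad(\chi\in\cV).
\end{equation}
This is \eqref{INS} tested against the solenoidal field $(J^{-1}F\chi)\circ\eta^{-1}$.

\subsection{Main results}

\begin{thm}[Uniform estimates]\label{T1}
For every $M\ge1$ there are $T_0,\ep_0,C>0$ with the following property. For $\ep\le\ep_0$ and all $M$-bounded data, \eqref{CNS}--\eqref{BC} has a unique strong solution on $[0,T_0]$, and
\[
\cN_{T_0}+\sup_{[0,T_0]}|h|_{H^{5/2}}\le C,\qquad \|\rho-1\|_{L^\infty}\le C\ep^{1/4}.
\]
\end{thm}

A \emph{trapped mode} of $\Omega_t$ is an $L^2$ eigenfunction of $-\Delta$ on $\Omega_t$, with the Dirichlet condition on $\Sigma_t$ and the Neumann condition on the bottom.

\begin{thm}[Convergence]\label{T2}
Take a sequence $\ep\to0$ and $M$-bounded data. Along a subsequence, $\eta^\ep\to\eta$ in $C([0,T_0];C^1_{loc})$, $h^\ep\to h$ in $C([0,T_0];H^s_{loc})$ for $s<5/2$, and $v^\ep\rightharpoonup v$ in $L^2X^1$. Moreover:
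\begin{enumerate}
\item[(a)] $(\eta,v)$ is a weak solution of \eqref{INS} for some $r\ge0$, and $v(0)$ is the solenoidal part of the weak limit of $v^\ep(0)$.
\item[(b)] For a.e.\ $t$ there is an at most countable, possibly empty, family of trapped modes $\Psi_j(t)$ of $\Omega_t$, with eigenvalues $\omega_j(t)^2$ and $\sum\|\Psi_j\|_{H^2}^2\le C$, such that
\[
r=\frac12\sum_j|\na\Psi_j|^2\quad\text{on }\Sigma_t .
\]
Also $|v^\ep-v|^2\rightharpoonup\sum|\na\Psi_j|^2\circ\eta$ and $|\sigma^\ep|^2\rightharpoonup\sum\omega_j^2\Psi_j^2\circ\eta$ in $L^1_{loc}([0,T_0]\times\overline\cS)$.
\item[(c)] On a given time interval, the limit solves \eqref{INS} with $r=0$ if and only if $v^\ep\to v$ strongly in $L^2_{loc}$. This is the case if $\Omega_t$ has no trapped mode for a.e.\ $t$.
\end{enumerate}
\end{thm}

The next two theorems give the exact amount of preparation that guarantees the usual limit.

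\begin{thm}[Vanishing acoustic data]\label{T3}
Consider $M$-bounded data such that $h_0^\ep\to h_0$ in $L^2(\R^2)$ and $(\sigma^\ep,v^\ep)(0)\to(0,v_0)$ in $L^2(\cS)$, where $\dv^0v_0=0$. Then the whole family converges to a weak solution of \eqref{INS} with $r=0$, and
\[
\sup_{[0,T_0]}\|(\sigma^\ep,v^\ep-v)\|_{L^2}+\|v^\ep-v\|_{L^2H^1}\to0 .
\]
The limit is the only weak solution with $r=0$ and these data which obeys the bounds of Theorem \ref{T1} on $v$ and $F$.
\end{thm}

\begin{thm}[Failure of the usual limit]\label{T4}
Let $h_0\in H^{5/2}$ with $h_0\ge0$ and $h_0\not\equiv0$. There is a smooth function $\sigma_0$ on $\overline{\Omega_0}$, with bounded support and vanishing near $\Sigma_0$, such that
\begin{equation}\label{Ray}
\|\na\sigma_0\|_{L^2(\Omega_0)}<\frac\pi2\|\sigma_0\|_{L^2(\Omega_0)} .
\end{equation}
Take any such $\sigma_0$ and $u_0=0$ as data, independent of $\ep$. Then there is $t_1>0$ such that every limit in Theorem \ref{T2} has $r(t)\not\equiv0$ for a.e.\ $t<t_1$. The limit surface is not stationary on any interval $[0,t]$, although the solution of \eqref{INS} with $r=0$ and data $(h_0,0)$ is the fluid at rest.
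\end{thm}

\begin{rmk}
The data of \cite[Theorem 1.1]{MRS} are $M$-bounded, and those of \cite[Theorem 1.2]{MRS} satisfy the hypotheses of Theorem \ref{T3}. So does any convergent $M$-bounded family whose acoustic part tends to zero in $L^2$, however slowly. In Theorem \ref{T4}, both $h_0$ and $\sigma_0$ can be arbitrarily small.
\end{rmk}

\begin{rmk}
We work at low regularity, and we do not extend the high order conormal bounds of \cite{MRS} to ill-prepared data. Theorem \ref{T2} identifies the form of $r$ but does not give evolution equations for the amplitudes of the $\Psi_j$.
\end{rmk}

\subsection{Main difficulties, general strategy}
The acoustic velocity is only as regular as the normal to the surface, while the kinematic condition makes the surface only as regular as the velocity. One derivative is lost, and \cite{MRS} pays for it with the factor $\ep^{1/2}$. We recover it instead. In Weber's form of the momentum equation the singular pressure disappears on solenoidal test fields. After integration in time, this equation is a stationary Stokes system for the displacement $\eta-\eta_0$, which is therefore two derivatives smoother than $v$. The nonlinear terms in that system have the form $\int_0^tA(F)\,\p_tF$. We have no uniform Lipschitz bound on $v$, so we estimate them as Young integrals \cite{Young}, using half a time derivative of $F$ in $X^1$.

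Several ingredients come from earlier work. As in \cite{MRS0,MRS}, we control the acoustic part through $\ep\p_t$ and use the projection of Beale \cite{Beale}. The damping of density derivatives goes back to \cite{MN}. Lions and Masmoudi \cite{LM} showed that the quadratic acoustic terms form a gradient in the interior. At a free surface this gradient leaves a trace, known in physics as radiation pressure \cite{HM}. Our description of it adapts the defect measure argument of M\'etivier and Schochet \cite{MS}. That a bulge in a layer traps waves is known \cite{BGRS,BEGK}, and our test function is of the type used in \cite{GJ}.

\textbf{Structure of the paper.} Section \ref{S2} states the a priori estimate. Sections \ref{S3}--\ref{S5} contain preliminaries, and Sections \ref{S6}--\ref{S9} prove the estimate. Theorem \ref{T1} is proved in Section \ref{S10}, Theorems \ref{T2} and \ref{T3} in Section \ref{S11}, and Theorem \ref{T4} in Section \ref{S12}.

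\section{Uniform a priori estimates}\label{S2}

\begin{thm}\label{Tap}
For every $M$ there is $C_0$, and for every $M,R$ there is $\kappa>0$, such that the following holds. If $T+\ep\le\kappa$ and a strong solution on $[0,T]$ with $M$-bounded data satisfies $\cN_T\le R$, then $\cN_T\le C_0$.
\end{thm}

This is the sum of Propositions \ref{P1}, \ref{P2}, \ref{P3} and \ref{P4}. In their proofs, $C$ depends only on $M$ and the physical constants, and $C_R$ may also depend on $R$. The letter $\sm$ denotes any quantity bounded by $C_R(T+\ep)^\delta$ for some absolute $\delta>0$. We choose $\kappa\le1$ so that the finitely many quantities $\sm$ that occur are as small as needed.

\section{Preliminaries I: useful lemmas}\label{S3}

\begin{lem}
The following estimates hold:
\begin{gather}
\|f\|_{L^\infty}\lesssim\|f\|_{X^{3/4}},\qquad \|fg\|_{L^2}\lesssim\|f\|_{H^{3/4}}\|g\|_{X^0},\qquad\|fg\|_{X^0}\lesssim\|f\|_{X^{3/4}}\|g\|_{X^0},\label{p1}\\
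\begin{split}
\|fg\|_{H^1}&\lesssim\|f\|_{X^{3/4}}\|g\|_{H^1}+\|f\|_{X^1}\|g\|_{H^{3/4}},\\
\|fg\|_{X^1}&\lesssim\|f\|_{X^{3/4}}\|g\|_{X^1}+\|f\|_{X^1}\|g\|_{X^{3/4}},
\end{split}\label{p2}\\
\|fg\|_{L^2}\lesssim\|f\|_{H^1}\|g\|_{L^2}^{1/2}\|g\|_{X^0}^{1/2},\qquad\|fg\|_{H^1}\lesssim\|f\|_{H^1}\|g\|_{H^1}^{1/4}\|g\|_{X^1}^{3/4},\label{p3}\\
\|f\|_{L^2X^{3/4}}\lesssim T^{1/8}\|f\|_{L^\infty X^0\cap L^2X^1},\qquad\|f\|_{L^2H^{3/4}}\lesssim T^{1/8}\|f\|_{L^\infty L^2\cap L^2H^1}.\label{p4}
\end{gather}
\end{lem}

\begin{proof}
Use $H^s(\cS)\subset L^\infty_zH_y^{s-1/2}$ for $s>1/2$. In $\R^2$ we have $H^{5/4}\subset L^\infty$, $H^{1/4}\subset L^{8/3}$, $H^1\subset L^8$ and $H^{1/2}\subset L^4$. This gives the first two bounds in \eqref{p1} and the first in \eqref{p3}. The other product bounds follow from the Leibniz rule and $\|f\|_{X^1}\simeq\|(f,\na f)\|_{X^0}$. Finally, \eqref{p4} follows from interpolation and H\"older's inequality.
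\end{proof}

Thus $\R+X^1$ is an algebra whose elements are multipliers on $L^2$, $H^1$ and $X^s$, $0\le s\le1$. It is stable under composition with smooth functions, by \eqref{p1} applied to $\bp f\,\na f$. We also note that
\begin{equation}\label{L1}
[f]_{1,Z}\le\|\p_tf\|_{L^2Z},\qquad\Big\|\int_0^tf\Big\|_{\cY(Z)}\le2\|f\|_{L^1Z}.
\end{equation}

The next lemma is a form of Young's inequality \cite{Young}.

\begin{lem}\label{LY}
Let $1/2<\beta<1$ and $\p_tg\in L^2L^2$. Then
\[
\|g-g(0)\|_{\cY(X^{3/4})}\lesssim T^{\beta-\frac12}[g]_{\beta,X^{3/4}},\qquad
\Big\|\int_0^tf\,\p_tg\Big\|_{\cY(X^0)}\lesssim T^{\beta-\frac12}\|f\|_{\cY(X^0)}[g]_{\beta,X^{3/4}}.
\]
\end{lem}

\begin{proof}
Normalize $g(0)=0$ and $[g]_{\beta,X^{3/4}}=\|f\|_{\cY(X^0)}=1$. Fix $\tau\le T$, and let $f_k(t),g_k(t)$ be the averages of $f,g$ over $[t-\tau_k,t]$, where $\tau_k=2^{-k}\tau$. Then $\p_tg_k=\tau_k^{-1}\delta_{\tau_k}g$, and $2(g_{k+1}-g_k)$ is the average of $\delta_{\tau_{k+1}}g$ over $[t-\tau_{k+1},t]$. With values in $X^{3/4}$, we get
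\[
\|g_{k+1}-g_k\|_{L^2_t}\lesssim\tau_k^\beta,\qquad\|g_{k+1}-g_k\|_{L^\infty_t}\lesssim\tau_k^{\beta-1/2},\qquad\|\p_tg_k\|_{L^2_t}\lesssim\tau_k^{\beta-1}.
\]
The same bounds hold for $f$ in $X^0$, with $1/2$ in place of $\beta$. Taking $\tau=T$ and summing gives the bound on $\sup\|g\|_{X^{3/4}}$. The bound on $[g]_{1/2}$ is clear, since only $\tau\le T$ matters in the supremum.

Let $I=\int_0^tf\p_tg$. In $L^1(\cS)$ we have $\delta_\tau I(t)=\lim_k\int_{t-\tau}^tf_k\p_tg_k$. Write
\[
f_{k+1}\p_tg_{k+1}-f_k\p_tg_k=(f_{k+1}-f_k)\p_tg_{k+1}-\p_tf_k\,(g_{k+1}-g_k)+\p_t\big(f_k(g_{k+1}-g_k)\big).
\]
By \eqref{p1}, the first two terms are $O(\tau_k^{\beta-1/2})$ in $L^1X^0$. Their integrals over $[t-\tau,t]$ are therefore $O(\tau^{1/2}\tau_k^{\beta-1/2})$ in $L^2X^0$. The last term contributes $O(\tau_k^\beta)$, and the term $k=0$ of the sequence is $O(\tau^\beta)$. Hence $[I]_{\beta,X^0}\lesssim1$. The first part of the proof, now in $X^0$, concludes.
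\end{proof}

\section{Preliminaries II: projections and linear estimates}\label{S4}

We say that $\eta$ is \emph{$L$-admissible} if $\eta_3=-1$ on $\Gamma$, $J>0$, $\|F-I\|_{X^1}+\|F^{-1}\|_{L^\infty}\le L$, and Korn's inequality $\|\phi\|_{H^1}\le L\|(S^\eta\phi,\phi)\|_{L^2}$ holds. The initial map is $C(M)$-admissible, because $\Omega_0$ is uniformly Lipschitz. Korn's inequality is stable under small uniform perturbations of $F$.

In this section $\eta_0$ is any $L$-admissible map, and constants depend on $L$. We set
\[
\la f,g\ra=\int J_0\,f\cdot g,\qquad B_0(U,\phi)=\la\cL^0U,\na^0\phi\ra+\la U,\phi\ra,\qquad\ell_{f,G}(\phi)=\int f\cdot\phi+\int G:\na\phi .
\]
The form $B_0$ is coercive on $V$. Let $H^1_\Sigma$ be the space of $H^1$ functions vanishing on $\Sigma$. The pair $(Z_0,Z_1)$ denotes either $(L^2,H^1)$ or $(X^0,X^1)$.

\subsection{Elliptic estimates}

\begin{lem}\label{Lell}
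Each of the following problems has a unique solution, which satisfies the stated bound.
\begin{enumerate}
\item[(i)] $\psi\in H^1_\Sigma$ and $\la\na^0\psi,\na^0\varphi\ra=\ell_{f,G}(\varphi)$ for all $\varphi\in H^1_\Sigma$. Then
\[
\|\na\psi\|_{X^0}\lesssim\|f\|_{L^2}+\|G\|_{X^0},\qquad\|\na\psi\|_{Z_1}\lesssim\|f\|_{Z_0}+\|G\|_{Z_1}.
\]
\item[(ii)] $U\in V$ and $B_0(U,\phi)=\ell_{f,G}(\phi)$ for all $\phi\in V$. Then $\|(U,\na U)\|_{Z_1}\lesssim\|f\|_{Z_0}+\|G\|_{Z_1}$.
\item[(iii)] $(U,Q)\in V\times L^2$, $B_0(U,\phi)-\la Q,\dv^0\phi\ra=\ell_{f,G}(\phi)$ for all $\phi\in V$, and $\dv^0U+\zeta Q=g$, where $\operatorname{Re}\zeta\ge0$. Then, uniformly in $\zeta$,
\[
\|(U,\na U,Q)\|_{Z_1}\lesssim\|f\|_{Z_0}+\|(G,g)\|_{Z_1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We give the proof of (iii). Parts (i) and (ii) follow from the same steps without $Q$, starting from the Lax--Milgram lemma, and do not use (iii). Let $\mathbf u=(U,\na U,Q)$.

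By (i), every $Q\in L^2$ equals $\dv^0\phi$ for some $\phi=\na^0\psi\in V$ with $\|\phi\|_{H^1}\lesssim\|Q\|_{L^2}$. This is the inf-sup condition. Testing with this $\phi$ and with $\bar U$ gives existence, uniqueness and
\begin{equation}\label{e0}
\|\mathbf u\|_{L^2}\lesssim\|\ell_{f,G}\|_{V'}+\|g\|_{L^2}.
\end{equation}
For the higher bounds we may mollify $\eta_0$ and the data in $y$. Then $\mathbf u$ is smooth in $y$, and the uniform bounds pass to the limit by uniqueness.

\emph{Horizontal derivatives.} The coefficients are smooth functions of $F_0$. Apply \eqref{e0} to $\bp\mathbf u$. By \eqref{p3} the commutators are $O(\|\mathbf u\|_{L^2}^{1/2}\|\mathbf u\|_{X^0}^{1/2})$ in $L^2$, so
\[
\|\mathbf u\|_{X^0}\lesssim\|f\|_{L^2}+\|(G,g)\|_{X^0}.
\]
For $\bp^2\mathbf u$, the commutators are $O(\|\mathbf u\|_{X^{3/4}})$ by \eqref{p1}, so
\[
\|\Lambda^2\mathbf u\|_{L^2}\lesssim\|f\|_{X^0}+\|(G,g)\|_{X^1}+\|\mathbf u\|_{X^{3/4}}.
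\]

\emph{Normal derivatives.} The matrix $\mathbf T=(\cL^0U-QI)\cof F_0-G$ satisfies $\dv\mathbf T=J_0U-f$. Hence
\[
\|\mathbf Te_3\|_{Z_1}\lesssim\|(\mathbf T,\bp\mathbf T,U,f)\|_{Z_0}.
\]
Let $n=F_0^{-T}e_3$. Modulo terms linear in $\bp U$, we have
\[
J_0^{-1}(\mathbf T+G)e_3=\mu|n|^2\p_3U+\big((\mu+\lambda)\,\p_3U\cdot n-Q\big)n,\qquad g=\p_3U\cdot n+\zeta Q .
\]
Since $2\mu+\lambda>0$, the numbers $1/(1+(2\mu+\lambda)\zeta)$ and $\zeta/(1+(2\mu+\lambda)\zeta)$ are bounded. So this system expresses $(\p_3U,Q)$ in terms of $(\mathbf T+G)e_3$, $g$ and $\bp U$, with coefficients bounded in $\R+X^1$. This gives the $H^1$ bound. It also gives the $X^1$ bound up to a term $\|\mathbf u\|_{X^{3/4}}$, which is absorbed by interpolation.
\end{proof}

Let $\bQ_0$ be the $\la\cdot,\cdot\ra$-orthogonal projection onto $\na^0H^1_\Sigma$, and let $\bP_0=\mathrm{Id}-\bQ_0$. By (i), both are bounded on $L^2$, $X^0$, $H^1$ and $X^1$. We write $\bP_\eta$ for the projection attached to another admissible map. Let $V_0=\{\phi\in V:\dv^0\phi=0\}$. Throughout, the test fields $\phi$ and $\chi$ are related by
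\begin{equation}\label{piola}
\chi=J_0F_0^{-1}\phi,\qquad\text{so that}\quad\dv\chi=J_0\dv^0\phi .
\end{equation}
This map is an automorphism of $V$, and it sends $V_0$ onto $\cV$.

\subsection{Two evolution problems}

\begin{lem}\label{Lqs}
Suppose that $U(t)\in V$, that $B_0(U,\phi)-\la Q,\dv^0\phi\ra=\ell_{f,G}(\phi)$ for all $\phi\in V$, and that $\ep^2\p_tQ+\dv^0U=g$. Then
\begin{align*}
\|(\na U,Q)\|_{L^\infty H^1}&\lesssim\|Q(0)\|_{H^1}+\|f\|_{L^\infty L^2}+\|(G,g)\|_{L^\infty H^1},\\
\|(\na U,Q)\|_{L^2X^1}+\|\ep Q\|_{\cY(X^1)}&\lesssim\ep\|Q(0)\|_{X^1}+\|f\|_{L^2X^0}+\|(G,g)\|_{L^2X^1}.
\end{align*}
\end{lem}

\begin{proof}
Let $\mathcal MQ=\dv^0U_Q$, where $B_0(U_Q,\phi)=\la Q,\dv^0\phi\ra$ for all $\phi\in V$. By Lemma \ref{Lell}(ii), $\mathcal M$ is bounded on $Z_1$. By (iii), $(\mathcal M+\zeta)^{-1}$ is bounded on $Z_1$ uniformly for $\operatorname{Re}\zeta\ge0$. The Dunford integral then gives $\|e^{-t\mathcal M}\|_{Z_1\to Z_1}\le Ce^{-ct}$.

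Now $\ep^2\p_tQ+\mathcal MQ=g'$, with $\|g'\|_{Z_1}\lesssim\|f\|_{Z_0}+\|(G,g)\|_{Z_1}$. Duhamel's formula bounds $Q$ in $L^\infty H^1$ as claimed. It also bounds $\|(Q,\ep^2\p_tQ)\|_{L^2X^1}+\ep\|Q\|_{L^\infty X^1}$ by the second right-hand side. To bound $[\ep Q]_{1/2}$, use $\|\delta_\tau Q\|_{L^2X^1}\le\tau\|\p_tQ\|_{L^2X^1}$ if $\tau\le\ep^2$, and $\|\delta_\tau Q\|_{L^2X^1}\le2\|Q\|_{L^2X^1}+\tau^{1/2}\|Q(0)\|_{X^1}$ otherwise. Finally, (ii) bounds $\na U$.
\end{proof}

\begin{lem}\label{Lpar}
Let $T\le1$, and let $w\in C([0,T];L^2)\cap L^\infty X^0\cap L^2(X^1\cap V_0)$ solve
\[
\frac d{dt}\la w,\phi\ra+B_0(w,\phi)=\ell(\phi):=\ell_{f,G}(\phi)+\int g_1g_2\,\phi\qquad(\phi\in V_0),
\]
where the last term is any trilinear contraction. Then
\[
\|w\|_{\cY(Z_0)}+\|w\|_{L^2Z_1}\lesssim\|w(0)\|_{Z_0}+\|f\|_{L^1Z_0}+\|G\|_{L^2Z_0}+T^{1/8}\|g_1\|_{L^2X^0}\|g_2\|_{L^\infty X^0}.
\]
\end{lem}

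\begin{proof}
Let $\mathcal W=L^\infty L^2\cap L^2H^1$, and let $\|\ell\|_*$ be the best constant in $\int_0^T|\ell(\phi)|\,dt\le\|\ell\|_*\|\phi\|_{\mathcal W}$. The energy identity gives $\|w\|_{\mathcal W}\lesssim\|w(0)\|_{L^2}+\|\ell\|_*$. Integrate the equation over $[t-\tau,t]$, test with $\delta_\tau w(t)$, and integrate in $t$. Fubini's theorem gives
\[
\int_\tau^T\|\delta_\tau w\|_{L^2}^2\,dt\lesssim\tau\big(\|\ell\|_*+\|w\|_{\mathcal W}\big)\|w\|_{\mathcal W}.
\]
The integral over $(0,\tau)$ is $O(\tau\|w\|_{\mathcal W}^2)$. Hence
\begin{equation}\label{par0}
\|w\|_{\cY(L^2)}+\|w\|_{L^2H^1}\lesssim\|w(0)\|_{L^2}+\|\ell\|_* .
\end{equation}
With \eqref{p1} and \eqref{p4}, this proves the case $(Z_0,Z_1)=(L^2,H^1)$.

For $i=1,2$ and $\phi$ in the dense subspace $V_0\cap X^1$, set
\[
\phi^{(i)}=J_0^{-1}F_0\,\p_i\chi\in V_0,\qquad w_i=\bP_0\big(F_0^{-T}\p_i(F_0^Tw)\big).
\]
Then $\la w_i,\phi\ra=-\la w,\phi^{(i)}\ra$, and so
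\begin{equation}\label{wi}
\frac d{dt}\la w_i,\phi\ra+B_0(w_i,\phi)=-\ell(\phi^{(i)})+\big[B_0(w,\phi^{(i)})+B_0(w_i,\phi)\big].
\end{equation}
Since $\bP_0w^{(i)}=w^{(i)}$, there are matrices $\beta_1,\beta_2$, bounded in $H^1$, such that
\[
\phi^{(i)}=\p_i\phi+\beta_1\phi,\qquad w_i=\p_iw+\beta_1w+\bP_0(\beta_2w).
\]
Integrating by parts in $y_i$ and using \eqref{p3}, we see that the bracket in \eqref{wi} is $O(\|w\|_{H^1}^{1/4}\|w\|_{X^1}^{3/4}\|\phi\|_{H^1})$.

Written in terms of $\chi$, the functional $\ell$ keeps its form, with one more trilinear term made of $G$, $\na(J_0^{-1}F_0)$ and $\chi$. In $\ell(\phi^{(i)})$ we move $\p_i$ off $\chi$, and we use
\[
\Big|\int\p_i(g_1g_2)\chi\Big|\lesssim\|g_1\|_{X^0}\|g_2\|_{X^0}\|\chi\|_{H^{3/4}} .
\]
By \eqref{p4}, the $*$-norm of $\phi\mapsto\ell(\phi^{(i)})$ is bounded by the right-hand side of the lemma with $Z_0=X^0$. We now apply \eqref{par0} to $w_i$. By \eqref{p3}, the difference $w_i-\p_iw$ is of lower order both in $L^2$ and in $H^1$. Young's inequality absorbs it, together with the bracket.
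\end{proof}

\section{Preliminaries III: reformulation of the momentum equation}\label{S5}

From here to Section \ref{S9} we work under the hypotheses of Theorem \ref{Tap}. The letter $A$ denotes any smooth tensor-valued function of $(F,F_0,\rho_0)$; note that $\rho=\rho_0J_0/J$ is one. The letter $\tA$ denotes such a function which vanishes when $F=F_0$ and $\rho_0=1$.

\begin{lem}\label{Lsm}
We have
\begin{gather}
\|(v,\sigma,\ep\na v)\|_{L^2X^{3/4}}+\|\dot v\|_{L^2H^{3/4}}\le\sm,\qquad
\|\ep\na v\|_{L^\infty H^{3/4}}\le C_R\ep^{1/8},\qquad\|\ep\sigma\|_{L^\infty X^{3/4}}\le C_R\ep^{1/4},\label{s1}\\
\|A\|_{\cY(\R+X^1)}+[A]_{5/8,X^{3/4}}\le C_R,\qquad\|\tA\|_{\cY(X^{3/4})}\le\sm .\label{s2}
\end{gather}
\end{lem}

\begin{proof}
The first bound is \eqref{p4}. The next two follow from $\|v\|_{H^{7/4}}\lesssim\|v\|_{L^2}^{1/8}\|v\|_{H^2}^{7/8}$ and $\|\sigma\|_{X^{3/4}}\lesssim\|\sigma\|_{H^1}^{1/4}\|\sigma\|_{X^1}^{3/4}$.

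By \eqref{L1}, $[F]_{1,X^0}\le C_R$, and by hypothesis $[F]_{1/2,X^1}\le R$. Interpolation gives $[F]_{5/8,X^{3/4}}\le C_R$. Lemma \ref{LY} then gives $\|F-F_0\|_{\cY(X^{3/4})}\le C_RT^{1/8}$. In particular $F$ is uniformly close to $F_0$, and $\rho$ is uniformly close to $1$. Now \eqref{s2} follows from Taylor's formula, the multiplier property of $X^1$, and $\|\rho_0-1\|_{X^{3/4}}\le\sm$.
\end{proof}

It follows that $\|A\|_{L^\infty}\le C$, that $\eta(t)$ is $C_R$-admissible, and that $B_\eta(\phi,\phi)\ge c\|\phi\|_{H^1}^2-C\|\phi\|_{L^2}^2$. Define
\[
\fe=\frac1{\ep^2}\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds=\frac{\sigma^2}2\big(1+O(\ep\sigma)\big),\qquad k=\frac{|v|^2}2-\fe,\qquad E=\rho_0^{-1}FF_0^{-1}.
\]
Since $\fe=A\sigma^2$, \eqref{p2} and \eqref{s1} give
\begin{equation}\label{k}
\|k\|_{L^1X^1}\le\sm .
\end{equation}

\begin{lem}\label{LW}
Let $\phi\in V$ and let $\chi$ be given by \eqref{piola}, so that $E\phi=\varrho^{-1}F\chi$. Then
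\begin{align}
\int F^T\p_tv\cdot\chi+B_\eta(v,E\phi)&=\frac1\ep\int\frac\sigma\rho\dv\chi-\int\na\fe\cdot\chi,\label{W0}\\
\frac d{dt}\int F^Tv\cdot\chi+B_\eta(v,E\phi)&=\frac1\ep\int\frac\sigma\rho\dv\chi+\int\na k\cdot\chi .\label{W}
\end{align}
Moreover, $\cR(U,\phi):=B_\eta(U,E\phi)-B_0(U,\phi)$ has the form
\begin{equation}\label{R}
\cR(U,\phi)=\int(\tA\na U):\na\phi+\int(A\na E)\,\na U\,\phi+\ell_{f_1,G_1}(\phi),
\end{equation}
where $f_1,G_1$ are linear in $U$ and $\|f_1\|_{Z_0}+\|G_1\|_{Z_1}\le C_R\|U\|_{Z_1}$.
\end{lem}

\begin{proof}
On $\Gamma$ the matrix $F$ preserves horizontal vectors, so $E\phi\in V$. We use it as a test function in \eqref{Lag}. By Piola's identity, $\cof F:\na(E\phi)=\dv(\chi/\rho)$. Also $\ep^{-1}\sigma\na(1/\rho)=-\na\fe$. This gives \eqref{W0}. Then \eqref{W} follows from $F^T\p_tv=\p_t(F^Tv)-\na|v|^2/2$.

For \eqref{R}, expand $\na(E\phi)$ in the viscous term. The functional $\ell_{f_1,G_1}$ collects $-\la U,\phi\ra$ and the friction term. The latter is $\int_\Gamma b\cdot\phi=\int\p_z(zb\cdot\phi)$ with $b=AU$.
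\end{proof}

\section{Energy estimates}\label{S6}

Taking $\phi=v$ in \eqref{Lag} gives
\begin{equation}\label{en0}
\frac d{dt}\int\varrho\Big(\frac{|v|^2}2+\fe\Big)+B_\eta(v,v)=0 .
\end{equation}

\begin{prop}\label{P1}
Let $\mathcal E=\int(\varrho|\dot v|^2+D^2/\varrho)$. Then
\begin{equation}\label{en1}
\mathcal E(t)+c\int_0^t\|\dot v\|_{H^1}^2\le\mathcal E(0)+\sm .
\end{equation}
Moreover, $\|(\dot v,D)\|_{L^\infty L^2}+\|\dot v\|_{L^2H^1}+\|\ep\p_tD\|_{L^2L^2}\le C$.
\end{prop}

\begin{proof}
By \eqref{p1} and \eqref{s1}, $\|\ep|\na v|^2\|_{L^2L^2}\le\sm$. Since
\[
\ep\p_tD=\cof F:\na\dot v+\ep\,\p_t\cof F:\na v,
\]
we obtain
\begin{equation}\label{Dt}
\|\ep\p_tD\|_{L^2L^2}\le C\|\dot v\|_{L^2H^1}+\sm .
\end{equation}
Apply $\ep\p_t$ to \eqref{Lag} and take $\phi=\dot v$. This is allowed, since \eqref{class} and \eqref{Lag} give $\varrho\,\p_t\dot v\in L^2V'$. Using $\ep\p_t\sigma=-\rho^2P'(\rho)D/\varrho$, we find
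\[
\tfrac12\mathcal E'+B_\eta(\dot v,\dot v)=I_1+I_2+I_3+I_4,
\]
where
\begin{gather*}
I_1=\int\frac{1-\rho^2P'(\rho)}{\ep\varrho}\,D\,\ep\p_tD,\qquad I_2=\int\frac{\rho^2P'(\rho)}\varrho\,D\;\p_t\cof F:\na v,\\
I_3=\int\sigma\,\p_t\cof F:\na\dot v,
\end{gather*}
and $I_4$ contains the terms in which $\ep\p_t$ falls on the coefficients of $B_\eta$.

First, $|I_1|\le C\|\sigma\|_{X^{3/4}}\|D\|_{L^2}\|\ep\p_tD\|_{L^2}$. Next, $\p_t\cof F:\na v$ is a sum of determinants $\det(\p_iv,\p_jv,\p_l\eta)$ with $i\ne j$, so it is $O(|\bp v||\na v|)$. By \eqref{p1},
\[
|I_2|\le C\|D\|_{L^2}\|v\|_{X^{3/4}}\|v\|_{X^1}.
\]
In $I_3$ we integrate by parts, using $\dv\p_t\cof F=0$. The boundary terms involve $(\cof F)e_3=\p_1\eta\times\p_2\eta$, which is vertical on $\Gamma$, so only $\Sigma$ contributes. Thus
\[
|I_3|\le C\int|\na v||\na\sigma||\dot v|+C\int_\Sigma|\sigma||\bp v||\dot v|\le C\|\sigma\|_{H^1}\|v\|_{X^1}\|\dot v\|_{H^{3/4}},
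\]
where we used $L^4\times L^4\times L^2$ on $\Sigma$. Finally,
\[
|I_4|\le C\big(\|\ep|\na v|^2\|_{L^2}+\|\ep\na v\|_{H^{3/4}}\|v\|_{H^1}\big)\|\dot v\|_{H^1}.
\]
By \eqref{s1} and \eqref{Dt}, each $I_j$ is $\sm$ in $L^1(0,T)$, and so is $\|\dot v\|_{L^2}^2$. This proves \eqref{en1}.

The data satisfy the boundary conditions, so $\rho_0\dot v(0)=\ep\dv^0\cL^0v(0)-\na^0\sigma_0$. Hence $\mathcal E(0)\le C$ by \eqref{H}, and the last assertion follows.
\end{proof}

\section{Uniform estimates for the compressible part}\label{S7}

\begin{prop}\label{P2}
$\|(\sigma,\ep\na v)\|_{L^\infty H^1\cap L^2X^1}+\|\ep\sigma\|_{\cY(X^1)}+\|D\|_{L^2X^0}\le C$.
\end{prop}

\begin{proof}
Let $U=\ep v$. We multiply \eqref{W0} by $\ep$ and use $\ep^2\p_t\sigma=-\rho P'(\rho)\dv^\eta U$. This gives
\begin{equation}\label{qs}
B_0(U,\phi)-\la\sigma,\dv^0\phi\ra=-\la\dot v,\phi\ra+\ell_{f,G}(\phi),\qquad\ep^2\p_t\sigma+\dv^0U=g,
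\end{equation}
where $g=\tA\na U$ and
\[
\ell_{f,G}(\phi)=\la\tA\dot v,\phi\ra-\cR(U,\phi)+\la(\rho^{-1}-1)\sigma,\dv^0\phi\ra-\la\na^0(\ep\fe),\phi\ra .
\]
We claim that
\begin{equation}\label{qs2}
\|f\|_{L^\infty L^2\cap L^2X^0}+\|(G,g)\|_{L^\infty H^1\cap L^2X^1}\le\sm .
\end{equation}
For $\tA\dot v$ and $(A\na E)\na U$, this follows from \eqref{p1} and Lemma \ref{Lsm}. For $\tA\na U$, it follows from \eqref{p2} and Lemma \ref{Lsm}. For $f_1$ and $G_1$, it follows from $\|U\|_{L^\infty H^1\cap L^2X^1}\le C_R\ep^{1/8}$. The quantities $(\rho^{-1}-1)\sigma$ and $\ep\fe$ have the form $b(\rho)\sigma$ with $b(1)=0$. They are $\sm$ in $L^2X^1$ by \eqref{p2}. They are $\sm$ in $L^\infty H^1$ because their gradients are $O(|\ep\sigma||\na\sigma|)$. This proves the claim.

Lemma \ref{Lqs}, Proposition \ref{P1} and $H^1\subset X^0$ now give all the bounds except the one on $D$. For that one, let
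\begin{equation}\label{q}
q=\frac{J-\varrho}\ep=\varrho\,\frac{\rho^{-1}-1}\ep,\qquad\text{so that}\quad D=\ep\p_tq .
\end{equation}
The bound on $\ep\sigma$ just proved gives $\|q\|_{X^1}\le C\|\sigma\|_{X^1}$. Integrating by parts in time,
\[
\int_0^T\|\Lambda D\|_{L^2}^2\,dt=\Big[\int\ep\Lambda^2q\;D\Big]_0^T-\int_0^T\!\!\int\Lambda^2q\;\ep\p_tD\le C .\qedhere
\]
\end{proof}

\section{Uniform estimates for the incompressible part}\label{S8}

We project the one-form $F^Tv$, using the projection of the \emph{initial} geometry:
\[
v^\sharp=F_0^{-T}F^Tv,\qquad w=\bP_0v^\sharp .
\]

\begin{prop}\label{P3}
$\|w\|_{\cY(X^0)}+\|v\|_{L^\infty X^0\cap L^2X^1}\le C$.
\end{prop}

\begin{proof}
Let $v^\flat=J_0^{-1}F_0\,JF^{-1}v$. It belongs to $V$, and $J_0\dv^0v^\flat=D$. Hence $\bQ_0v^\flat=\na^0\psi$, where $\la\na^0\psi,\na^0\varphi\ra=-\int D\varphi$ for all $\varphi\in H^1_\Sigma$. By Lemma \ref{Lell}(i), $\|\na\psi\|_{Z_1}\le C\|D\|_{Z_0}$. We have
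\begin{equation}\label{dec}
v-w=\na^0\psi+e,\qquad e=(v-v^\sharp)+\bQ_0(v^\sharp-v^\flat).
\end{equation}
Both $v-v^\sharp$ and $v^\sharp-v^\flat$ have the form $\tA v$. By \eqref{p1}, \eqref{p2} and Lemma \ref{Lsm}, $\|e\|_{L^\infty X^0\cap L^2X^1}\le\sm$. Propositions \ref{P1} and \ref{P2} then give $\|v-w\|_{L^\infty X^0\cap L^2X^1}\le C$.

For $\phi\in V_0$ we have $\int F^Tv\cdot\chi=\la w,\phi\ra$, and the singular term in \eqref{W} vanishes. So
\begin{equation}\label{weq}
\frac d{dt}\la w,\phi\ra+B_0(w,\phi)=B_0(w-v,\phi)-\cR(v,\phi)+\la\na^0k,\phi\ra .
\end{equation}
We apply Lemma \ref{Lpar} with $g_1=\na v$ and $g_2=A\na E$. By \eqref{R}, \eqref{k} and Lemma \ref{Lsm}, the last two terms of \eqref{weq} contribute $\sm$. For both choices of $(Z_0,Z_1)$ we obtain
\begin{equation}\label{west}
\|w\|_{\cY(Z_0)}+\|w\|_{L^2Z_1}\le C\big(\|v(0)\|_{Z_0}+\|D\|_{L^2Z_0}\big)+\sm .
\end{equation}
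The choice $(X^0,X^1)$ proves the proposition.
\end{proof}

\section{Regularity of the flow map and of the surface}\label{S9}

\begin{prop}\label{P4}
$\|F-F_0\|_{\cY(X^1)}\le C$.
\end{prop}

\begin{proof}
Let $\xi=\eta-\eta_0=\int_0^tv$. We integrate in time both \eqref{weq} and the identity $\dv^0v=-\p_t\log\rho+\tA\na v$. For $\phi\in V_0$ this gives
\begin{equation}\label{xi}
B_0(\xi,\phi)=\la w(0)-w(t),\phi\ra+\ell_{f,G}(\phi),\qquad\dv^0\xi=\log\frac{\rho_0}\rho+g,
\end{equation}
where
\[
f=\int_0^t\big(J_0\na^0k-f_1-(A\na E)\p_tF\big),\qquad G=-\int_0^t\big(\tA\p_tF+G_1\big),\qquad g=\int_0^t\tA\p_tF .
\]
The terms with $k$, $f_1$ and $G_1$ are $\sm$ in $\cY(X^0)$, $\cY(X^0)$ and $\cY(X^1)$ respectively, by \eqref{L1}. By \eqref{s2} and Lemma \ref{LY} with $\beta=5/8$, the integrals of $(A\na E)\p_tF$ and of $\tA\p_tF$ are $\sm$ in $\cY(X^0)$. For the gradient of the latter, we integrate by parts in time:
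\[
\na\int_0^t\tA\,\p_tF=\big[\tA\,\na F\big]_0^t-\int_0^t\p_t\tA\,\na F+\int_0^t\na\tA\,\p_tF .
\]
In $\cY(X^0)$, the first term is at most $C\|\tA\|_{\cY(X^{3/4})}\|\na F\|_{\cY(X^0)}\le\sm$. The other two are $\sm$ by Lemma \ref{LY}. Altogether,
\[
\|f\|_{\cY(X^0)}+\|(G,g)\|_{\cY(X^1)}\le\sm .
\]
By \eqref{xi} and the coercivity of $B_0$, $\xi(t)$ is the field $U$ of Lemma \ref{Lell}(iii) with $\zeta=0$ and these data. The solution operator is linear and independent of time, so it also bounds time increments. Therefore
\[
\|\na\xi\|_{\cY(X^1)}\le C\big(\|w\|_{\cY(X^0)}+\|\log\rho\|_{\cY(X^1)}\big)+\sm\le C,
\]
by Propositions \ref{P2} and \ref{P3}.
\end{proof}

This completes the proof of Theorem \ref{Tap}. Since $F$ is uniformly close to $F_0$, the map $\eta(t)$ is a diffeomorphism onto a layer $\Omega_t$. Its trace on $\Sigma$ is $(Y,h\circ Y)$, where $\na Y$ is uniformly close to $I$. The trace of $X^1$ lies in $H^{3/2}$, so $Y-\mathrm{id}$ and $h\circ Y$ are bounded in $H^{5/2}(\R^2)$. Since $H^{3/2}$ is an algebra and bi-Lipschitz maps preserve $H^{1/2}$, the chain rule gives $|h(t)|_{H^{5/2}}\le C$.

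\section{Proof of Theorem \ref{T1}}\label{S10}

We need local existence for fixed $\ep$ in the class \eqref{class}. The argument is the classical one (compare \cite{SV}).

\begin{lem}\label{Lloc}
Fix $\ep$. Let $\eta_0$ be $L$-admissible, let $\rho_0-1\in X^1$ with $1/2\le\rho_0\le2$, and let $v_0\in H^2\cap V$ satisfy the stress and bottom conditions. Then \eqref{Lag} has a unique strong solution, on a time interval depending only on $\ep$, $L$, $\|\rho_0-1\|_{X^1}$ and $\|v_0\|_{H^2}$.
\end{lem}

\begin{proof}
Take $\bar v$ in the ball of radius $R$ of the space \eqref{class}, with $\bar v(0)=v_0$. Define $\bar\eta,\bar F,\bar\sigma$ from $\bar v$, and solve the linear problem
\[
\int\varrho\,\p_tv\cdot\phi+B_0(v,\phi)=\ell(\phi):=B_0(\bar v,\phi)-B_{\bar\eta}(\bar v,\phi)+\frac1\ep\int\bar\sigma\cof\bar F:\na\phi,\qquad v(0)=v_0 .
\]
Write $\ell=\ell_{f,G}$, treating the friction as in Lemma \ref{LW}. We have $\|\bar F-F_0\|_{L^\infty X^1}\le T^{1/2}R$ and $\|\p_t\bar F\|_{L^\infty H^1}\le R$. So \eqref{p1}, \eqref{p2} and \eqref{p4} give
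\[
\|f\|_{L^2X^0}+\|G\|_{L^2X^1}+\|f-f(0)\|_{L^\infty L^2}+\|G-G(0)\|_{L^\infty H^1}+\|\p_t\ell\|_{L^2V'}\le C_{\ep,R}T^{1/8}.
\]
By the boundary conditions, $\ell|_{t=0}-B_0(v_0,\cdot)$ is represented by an $L^2$ function. The variational theory, applied to the equation differentiated in time, bounds $\p_tv$ in $C([0,T];L^2)\cap L^2V$. Lemma \ref{Lell}(ii) then gives the rest of \eqref{class}. The norm of $v$ is at most $C_\ep+C_{\ep,R}T^{1/8}$. The same product estimates, applied to differences, give the Lipschitz constant $C_{\ep,R}T^{1/8}$. So $\bar v\mapsto v$ is a contraction for $R$ large and $T$ small.
\end{proof}

For a strong solution, $T\mapsto\cN_T$ is continuous, because $F$ and $\sigma$ belong to $H^1(0,T;X^1)$. By \eqref{H}, its limit at $T=0$ is bounded in terms of $M$, and we may assume that it is at most $C_0$. Take $R=C_0+1$ and $T_0=\ep_0=\kappa/2$. By Theorem \ref{Tap} and continuity, $\cN_T\le C_0$ for every $T\le T_0$ up to which the solution exists. At such times $\eta(T)$ is $C$-admissible, $\|\rho(T)-1\|_{X^1}\le C$ and $\|v(T)\|_{H^2}\le C/\ep$. Lemma \ref{Lloc} therefore continues the solution up to $T_0$. The bounds on $h$ and $\rho$ come from Section \ref{S9} and \eqref{s1}. \qed

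\section{Convergence}\label{S11}

In this section $T=T_0$. Quantities without the superscript $\ep$ refer to the limit.

\subsection{Passage to the limit}
The family $F^\ep-I$ is bounded in $L^\infty X^1$, and $\p_tF^\ep$ is bounded in $L^2X^0$. Along a subsequence, $F^\ep\to F$ in $C([0,T];X^{3/4}_{loc})$, hence locally uniformly, and $v^\ep\rightharpoonup v$ in $L^2X^1$. The convergence of $h^\ep$ follows. Since $\rho^\ep\to1$ uniformly, both $J^\ep$ and $\varrho^\ep$ tend to $J=J_0$.

We first treat the boundary term in \eqref{W}. The inequality $|f|^2_{L^{8/3}(\Sigma)}\lesssim|f|^2_{H^{1/4}(\Sigma)}\lesssim\|f\|_{X^0}\|f\|_{H^1}$ shows that $|v^\ep|^2$ is bounded in $L^2(0,T;L^{4/3}(\Sigma))$. We may therefore assume that, in this space,
\begin{equation}\label{defr}
\tfrac12|v^\ep-v|^2\rightharpoonup r\ge0 .
\end{equation}
By \eqref{BC} and \eqref{s1}, $|\sigma^\ep|_{L^2(\Sigma)}\le C\ep^{1/8}$, while $|\sigma^\ep|_{L^4(\Sigma)}\le C$. So $\fe^\ep\to0$ on $\Sigma$, and for $\chi\in\cV$,
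\[
\int\na k^\ep\cdot\chi=\int_\Sigma k^\ep\chi_3\ \rightharpoonup\ \int_\Sigma\Big(\frac{|v|^2}2+r\Big)\chi_3\qquad\text{in }L^2(0,T).
\]

In $\int_0^tB_{\eta^\ep}(v^\ep,F^\ep\chi/\varrho^\ep)$, only one term is a product of two weakly convergent factors. It has the form $\int_0^t\!\int b^\ep\,\p_tF^\ep\,\chi$, where $b^\ep=A^\ep\na(F^\ep/\varrho^\ep)$ is bounded in $\cY(X^0)$ and converges weakly to the corresponding limit $b$. Let $\theta(y)$ be a cut-off function. By interpolation, $[\theta(F^\ep-F)]_{9/16,X^{3/4}}\to0$. By Lemma \ref{LY}, $\int_0^tb^\ep\p_t(F^\ep-F)$ is bounded in $L^2$ and tends to zero locally. Also $\int_0^t\!\int b^\ep\p_tF\chi\to\int_0^t\!\int b\,\p_tF\chi$. So this term converges.

Thus the time integral of \eqref{W} converges to that of \eqref{weak}. Moreover, $\int F^{\ep T}v^\ep\cdot\chi$ converges uniformly in $t$, since its derivative is bounded in $L^2(0,T)$.

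Now decompose $v^\ep$ in the geometry of $\eta^\ep(t)$:
\[
v^\ep=m^\ep+\na^{\eta^\ep}\psi^\ep,\qquad m^\ep=\bP_{\eta^\ep(t)}v^\ep .
\]
Since $\int J^\ep\na^{\eta^\ep}\psi^\ep\cdot\na^{\eta^\ep}\varphi=-\int D^\ep\varphi$ for $\varphi\in H^1_\Sigma$, Lemma \ref{Lell}(i) bounds $\psi^\ep$ in $L^\infty H^2$. By \eqref{q}, $D^\ep\rightharpoonup0$ in space-time, and hence $\psi^\ep\rightharpoonup0$.

For $\chi\in\cV$ we have $\int F^{\ep T}m^\ep\cdot\chi=\int F^{\ep T}v^\ep\cdot\chi$. An $\eta(t)$-solenoidal field $m$ is determined by the numbers $\int F^Tm\cdot\chi$. So $m^\ep(t)$ converges weakly in $L^2$ for every $t$, and its limit is a representative of $v$. This also identifies $v(0)$. Since $m^\ep$ is bounded in $L^\infty L^2\cap L^2H^1$, Ehrling's lemma gives
\begin{equation}\label{strong}
m^\ep\to v\quad\text{in }L^2(0,T;H^{3/4}_{loc}).
\end{equation}

Finally, $\bP_{\mathrm{id}}(F^Tv)$ lies in $L^2\cV$, and by \eqref{weak} its time derivative lies in $L^2\cV'$. It is therefore continuous in $L^2$, and so is $v=\bP_{\eta(t)}\big(F^{-T}\bP_{\mathrm{id}}(F^Tv)\big)$. This proves (a), except for the integrability of $r$, which follows from (b).

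\subsection{The radiation pressure}
Let $\mathbb H=H^2\cap H^1_\Sigma$. After a further extraction, $\psi^\ep\otimes\psi^\ep\rightharpoonup\cK_t$ weakly-$*$ in $L^\infty(0,T;\mathbb H\otimes\mathbb H)$, and $\sigma^\ep\otimes\sigma^\ep\rightharpoonup\mathcal C_t$ in $L^\infty(0,T;H^1\otimes H^1)$. Both limits are symmetric and nonnegative, and they have bounded trace by Fatou's lemma. We regard them as operators on $L^2(J\,dx)$, whose scalar product is $\la\cdot,\cdot\ra$. Let $\cA_t$ be the self-adjoint operator defined by the form $\la\na^\eta\psi,\na^\eta\varphi\ra$ on $H^1_\Sigma$. It is the pull-back of the mixed Laplacian of $\Omega_t$. We claim that
\begin{equation}\label{comm}
\cA_t\cK_t=\mathcal C_t\qquad\text{for a.e. }t .
\end{equation}

Let $f,g\in C_c^\infty(\overline\cS\setminus\Sigma)$ and $\theta\in C_c^\infty(0,T)$. The field $\chi=e_3\int_{-1}^zJg\,dz'$ belongs to $V$, and $\dv\chi=Jg$. Set
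\[
\alpha^\ep(t)=\int F^{\ep T}v^\ep\cdot\chi=\int F^{\ep T}m^\ep\cdot\chi-\la\psi^\ep,g\ra .
\]
The first term on the right converges strongly in $L^2(0,T)$. By \eqref{W}, $\ep\p_t\alpha^\ep=\la\sigma^\ep,g\ra+o(1)$ in $L^1(0,T)$. By \eqref{q}, $\int q^\ep f=-\la\sigma^\ep,f\ra+o(1)$ uniformly in $t$. Using $D^\ep=\ep\p_tq^\ep\rightharpoonup0$, we obtain
\begin{align*}
\int_0^T\theta\,\la\na^\eta\psi^\ep,\na^\eta f\ra\la\psi^\ep,g\ra\,dt
&=\int_0^T\theta\,\Big(\int D^\ep f\Big)\alpha^\ep\,dt+o(1)\\
&=-\int_0^T\theta\,\Big(\int q^\ep f\Big)\ep\p_t\alpha^\ep\,dt+o(1)=\int_0^T\theta\,\la\sigma^\ep,f\ra\la\sigma^\ep,g\ra\,dt+o(1).
\end{align*}
Hence $\la\na^\eta\cK_tg,\na^\eta f\ra=\la\mathcal C_tg,f\ra$, and \eqref{comm} follows by density.

Since $\mathcal C_t$ is bounded and symmetric, \eqref{comm} gives $\cK_t\cA_tg=\cA_t\cK_tg$ for all $g$ in the domain of $\cA_t$. An eigenspace of the compact operator $\cK_t$ with nonzero eigenvalue is finite-dimensional and lies in that domain, so it is invariant under $\cA_t$. Diagonalizing $\cA_t$ on each such eigenspace, we get
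\[
\cK_t=\sum_j\psi_j\otimes\psi_j,\qquad\cA_t\psi_j=\omega_j^2\psi_j,\qquad\mathcal C_t=\sum_j\omega_j^2\,\psi_j\otimes\psi_j .
\]
Because $L^2$ is dense in $\mathbb H'$, the first expansion also holds in $\mathbb H\otimes\mathbb H$, and $\sum\|\psi_j\|_{H^2}^2\le C$.

The integrals of $|\na^\eta\psi|^2$ over bounded subsets of $\cS$ or of $\Sigma$ are compact quadratic forms on $\mathbb H$. Their values at $\psi^\ep$ therefore converge, weakly in time, to the sums of their values at the $\psi_j$. The same holds for $\sigma^2$ on $H^1$. Together with \eqref{defr} and \eqref{strong}, this proves (b) with $\Psi_j=\psi_j\circ\eta^{-1}$. The bound on $r$ in $L^1\cap L^2$ follows from the trace theorem.

We turn to (c). Suppose that $r(t)=0$. Then each $\Psi_j$ vanishes on $\Sigma_t$ together with its gradient. Its extension by zero solves the Helmholtz equation in $\{z>-1\}$, so it is analytic and hence zero. Thus
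\begin{equation}\label{equiv}
r(t)=0\iff\cK_t=0 .
\end{equation}
By (b), $\cK$ vanishes on a time interval exactly when $v^\ep\to v$ in $L^2_{loc}$ there.

It remains to see that \eqref{weak} determines $r$. If it also holds with $0$ in place of $r$, then $\int_\Sigma r\chi_3=0$ for all $\chi\in\cV$. Take $\chi=(b(y),-(1+z)\dv_yb)$ with $b\in C_c^\infty(\R^2)^2$. This gives $\na_yr=0$, and so $r=0$ because $r\in L^1$. Theorem \ref{T2} is proved. \qed

\subsection{Uniqueness for the limit system with $r=0$}\label{Suniq}
Let $(\eta,v)$ and $(\eta',v')$ be weak solutions with $r=0$ and the same data, whose norms are at most $R$. They satisfy \eqref{dec}, \eqref{weq} and \eqref{xi} with $\rho=1$ and $\sigma=D=0$. The integration by parts in Section \ref{S9} remains valid, by mollification in time. Set
\[
\Delta=\|v-v'\|_{L^\infty X^0\cap L^2X^1}+\|F-F'\|_{\cY(X^1)} .
\]
As in Lemma \ref{Lsm}, the difference $\delta A=A(F)-A(F')$ of any coefficient satisfies
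\[
\|\delta A\|_{\cY(X^1)}+[\delta A]_{5/8,X^{3/4}}\le C_R\Delta,\qquad\|\delta A\|_{\cY(X^{3/4})}+\|v-v'\|_{L^2X^{3/4}}\le C_RT^{1/8}\Delta .
\]
Each term bounded by $\sm$ in Sections \ref{S8} and \ref{S9} is multilinear in $v$ and the coefficients. Its difference is a sum of terms of the same form, with one factor replaced by a difference. The same estimates bound it by $C_RT^{1/8}\Delta$.

Hence \eqref{dec} and Lemma \ref{Lpar} give
\[
\|w-w'\|_{\cY(X^0)}+\|v-v'\|_{L^\infty X^0\cap L^2X^1}\le C_RT^{1/8}\Delta .
\]
Then \eqref{xi} gives the same bound for $\|F-F'\|_{\cY(X^1)}$. After decreasing $T_0$ in terms of $M$, we conclude that $\Delta=0$.

\subsection{Proof of Theorem \ref{T3}}
We first show that a weak solution satisfies the energy identity
\begin{equation}\label{enlim}
\frac12\int J|v(t)|^2+\int_0^tB_\eta(v,v)=\frac12\int J|v(0)|^2+\int_0^t\!\!\int_\Sigma r\,\hat v_3,\qquad\hat v=JF^{-1}v .
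\end{equation}
Let $\mathcal G=J^{-1}F^TF$, so that $F^Tv=\mathcal G\hat v$. We have $\hat v\in L^2\cV\cap L^4L^4$ and $\p_t\mathcal G\in L^2L^2$. Divide the identity
\[
\delta_\tau\int\mathcal G\hat v\cdot\hat v=\int\delta_\tau(F^Tv)\cdot\big(\hat v+\hat v(\cdot-\tau)\big)-\int(\delta_\tau\mathcal G)\,\hat v\cdot\hat v(\cdot-\tau)
\]
by $\tau$, use \eqref{weak}, and let $\tau\to0$. Since $\int\p_t\mathcal G\,\hat v\cdot\hat v=\int_\Sigma|v|^2\hat v_3$, the cubic terms cancel and \eqref{enlim} follows.

Now take a subsequence as in Theorem \ref{T2}. Its limit has $v(0)=v_0$. Let $\tilde v^\ep=v^\ep-v$. The set $\{\hat v(t)\}$ is compact in $L^2$ and lies in the $L^2$ closure of $\cV$. So, uniformly in $t$,
\[
\int\varrho^\ep v^\ep\cdot v=\int F^{\ep T}v^\ep\cdot\hat v+o(1)\to\int J|v|^2 .
\]
Also $\int_0^tB_{\eta^\ep}(\tilde v^\ep,v)\to0$ and $\int_0^tB_{\eta^\ep}(v,v)\to\int_0^tB_\eta(v,v)$, uniformly in $t$ by equicontinuity. The initial energies converge by hypothesis. Subtracting \eqref{enlim} from the integral of \eqref{en0}, and using \eqref{defr}, we get
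\[
\int\varrho^\ep\Big(\frac{|\tilde v^\ep|^2}2+\fe^\ep\Big)(t)+\int_0^tB_{\eta^\ep}(\tilde v^\ep,\tilde v^\ep)=-\frac12\int_0^t\!\!\int_\Sigma|\tilde v^\ep|^2\hat v_3+o(1),
\]
uniformly in $t$. The boundary integral is at most $C\|v\|_{X^{3/4}}\|\tilde v^\ep\|_{L^2}\|\tilde v^\ep\|_{H^1}$, and $\|v\|_{X^{3/4}}^2\in L^1(0,T)$. Korn's and Gronwall's inequalities give the stated strong convergence, and so $r=0$. By Section \ref{Suniq}, the limit does not depend on the subsequence. \qed

\section{Proof of Theorem \ref{T4}}\label{S12}

\textbf{Step 1: the data.} Let $\mathfrak q(\psi)=\int_{\Omega_0}\big(|\na\psi|^2-\frac{\pi^2}4\psi^2\big)$. Choose $\theta_n\in C_c^\infty(\R^2)$, equal to $1$ for $|y|\le n$, with $\|\na\theta_n\|_{L^2}\to0$; this is possible in two dimensions. Let $\psi_n=-\theta_n(y)\sin(\pi z/2)$ for $z<0$, and $\psi_n=0$ for $z\ge0$. Then $\mathfrak q(\psi_n)=\frac12\|\na\theta_n\|_{L^2}^2$.

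Since $h_0>0$ on an open set, there is $\varphi\in C_c^\infty(\Omega_0)$ with $\int\varphi(y,0)\,dy=1$. For $n$ large, an integration by parts gives
\[
\mathfrak q(\psi_n+s\varphi)=\mathfrak q(\psi_n)-\pi s+s^2\mathfrak q(\varphi).
\]
This is negative for $s>0$ small and $n$ large. The function $\psi_n+s\varphi$ is in $H^1$ and vanishes on $\Sigma_0$. Approximating it by smooth functions vanishing near $\Sigma_0$ gives \eqref{Ray}. The data $(h_0,\sigma_0,0)$ are $M$-bounded for some $M$ independent of $\ep$.

\textbf{Step 2: energy bounds.} We use the estimates of Sections \ref{S6}--\ref{S8} with $T=t_1\le T_0$, so that $\sm\le C(t_1+\ep)^\delta$. We drop the superscript $\ep$ and write $\|\cdot\|$ for the norm of $\la\cdot,\cdot\ra$. We have $v(0)=0$ and $\|D\|_{L^2L^2}\le Ct_1^{1/2}$. So \eqref{dec} and \eqref{west} give
\begin{equation}\label{c1}
\|v-\na^0\psi\|_{L^\infty L^2}+\|v\|_{L^2H^1}\le\sm .
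\end{equation}
Then \eqref{en0} and \eqref{en1} give, for $t\le t_1$,
\begin{equation}\label{c2}
\|\sigma\|^2+\|v\|^2\ge\|\sigma_0\|^2-\sm,\qquad\|\dot v\|^2+\|D/J_0\|^2\le\|\na^0\sigma_0\|^2+\sm .
\end{equation}

\textbf{Step 3: the wave cannot escape.} By \eqref{Ray}, we can fix $\gamma>2/\pi$ with $\gamma\|\na^0\sigma_0\|<\|\sigma_0\|$. Choose $\cO=\cS\cap\{|y|\le R_0\}$ such that $\frac2\pi(1+h_0)\le\gamma$ for $|y|>R_0$. The map $\eta_0$ preserves vertical lines. On a segment of length $1+h_0$, the lowest Dirichlet--Neumann eigenvalue is $\pi^2/(4(1+h_0)^2)$. So the $\la\cdot,\cdot\ra$-norm of $\vartheta\in H^1_\Sigma$ on $\cS\setminus\cO$ is at most $\gamma\|\na^0\vartheta\|$.

Suppose that $\la\na^0\vartheta,\na^0\varphi\ra=-\la g,\varphi\ra$ for all $\varphi\in H^1_\Sigma$. Taking $\varphi=\vartheta$, we deduce
\begin{equation}\label{c3}
\|\na^0\vartheta\|^2\le\gamma^2\|g\|^2+C\|g\|_{L^2(\cO)}\|\na\vartheta\|_{L^2(\cO)} .
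\end{equation}
First take $g=D/J_0$, so that $\vartheta=\psi$. With \eqref{c1}, this gives
\[
\|v\|^2\le\gamma^2\|D/J_0\|^2+C\|v\|_{L^2(\cO)}+\sm .
\]
Next take $g=\sigma$, and use $\phi=\na^0\vartheta\in V$ in \eqref{qs}. By \eqref{qs2} and \eqref{s1}, $\|\sigma\|^2\le\|\dot v\|\,\|\na^0\vartheta\|+\sm$. With \eqref{c3}, this gives
\[
\|\sigma\|^2\le\gamma^2\|\dot v\|^2+C\|\sigma\|_{L^2(\cO)}+\sm .
\]
Adding the two bounds and using \eqref{c2}, we obtain
\[
0<\|\sigma_0\|^2-\gamma^2\|\na^0\sigma_0\|^2\le C\|(\sigma,v)(t)\|_{L^2(\cO)}+\sm .
\]
So there is $c_*>0$ such that, for all small $t_1$ and $\ep$,
\[
\|(\sigma^\ep,v^\ep)(t)\|_{L^2(\cO)}\ge c_*\qquad(0\le t\le t_1).
\]

\textbf{Step 4: conclusion.} Since $D^\ep\rightharpoonup0$, the potential $\psi$ in \eqref{c1} tends weakly to zero. The limit velocity therefore satisfies $\|v(t)\|_{L^2}\le Ct_1^\delta\le c_*/2$, if $t_1$ is small. By Theorem \ref{T2}(b), $\cK_t\ne0$ for a.e.\ $t<t_1$. By \eqref{equiv}, $r(t)\not\equiv0$ for these $t$.

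Suppose finally that $h=h_0$ on some interval $[0,t]$. Then the normal velocity vanishes on the surface, that is, $\hat v_3=0$ on $\Sigma$. By \eqref{enlim} and Gronwall's inequality, $v=0$ on $[0,t]$. The limit then solves \eqref{INS} with $r=0$ on this interval. Since \eqref{weak} determines $r$, this is a contradiction. \qed

\end{document}
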